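\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rb}{\rho_{\rm b}}
\newcommand{\br}{\bar\rho}
\begin{document}

\title{Two-dimensional Coulomb gases inside a mirror: a phase transition from a fluid to concentric shells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the one-component Coulomb gas in a disc or an ellipse bounded by an ideal conductor, with a background charge that is uniform in the hyperbolic metric. This is the plasma on the pseudosphere, and the mirror version of the hard-wall gases that Nagao, Akemann, Kieburg and Parra solved at inverse temperature $\beta=2$. We prove that it has a symmetry-breaking phase transition. Let $\kappa$ be the inverse square of the Debye length in units of the curvature, and assume that $\kappa$ is small. Below $\kappa\log\beta=\pi/2$ all correlation functions have a thermodynamic limit, which is conformally invariant. Above this value the particles order into concentric shells that persist at arbitrary distance from the wall. There is then no thermodynamic limit, and no limit point is conformally invariant. The threshold is asymptotically exact as $\kappa\to0$. The proof reduces the density, uniformly in the volume, to a small perturbation of the delayed logistic equation.
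\end{abstract}

\section{Introduction}

A one-component Coulomb gas in two dimensions consists of identical charges with logarithmic repulsion, held together by a neutralising background or by a wall. A basic question about it is whether its qualitative behaviour changes with the inverse temperature $\beta$.

At $\beta=2$ the gas is determinantal, and much is known. Nagao, Akemann, Kieburg and Parra \cite{NAKP} solved a family of gases behind an elliptic hard wall. In the circular case their weight is $(1-|z|^2)^a$, as for truncated unitary matrices \cite{ZS}, and the correlations in the interior converge to those of a conformally invariant Bergman process. Universality at $\beta=2$ has since been studied at weak non-Hermiticity \cite{AB,Am}, at hard walls \cite{CW}, and for particles at macroscopic distance from the bulk of the gas \cite{BGNW}. The last paper raises the question of other temperatures.

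At large $\beta$ the gas is expected to order, a problem that is recalled as open in \cite{NAKP}. Simulations in the flat plane show freezing near $\beta=140$ \cite{CLWH}, and we refer to \cite{Lewin} for a review. The existence of a fluid phase was established only recently \cite{BL}. Broken translation symmetry has been proved on the line \cite{Kunz} and on thin cylinders \cite{AJJ}, but there it holds at all temperatures. We know of no proof that a two-dimensional one-component plasma in the continuum passes from a homogeneous to an ordered state as it is cooled.

In this paper we prove such a transition and locate it. The potential in \cite{NAKP} is meant to imitate a mirror at the wall. We use an actual mirror, so that the particles interact through the Green function of the domain. The resulting gas is the plasma on the pseudosphere of \cite{JT,FJT}, and at $\beta=2$ it has the same interior limit as the circular gas of \cite{NAKP}. For a small background density $\rb$, define $\beta_*$ by
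\begin{equation}\label{bstar}
\beta_*\log\beta_*=\pi/\rb .
\end{equation}
We show that the gas is a conformally invariant fluid for $2\le\beta\le(1-o(1))\beta_*$, and that it forms concentric shells from $\beta=(1+o(1))\beta_*$ up to $\beta$ of order $1/\rb$.

The mechanism is the following. In hyperbolic geometry, most of the charges that effectively repel a given particle lie closer to the wall, by a distance of at least $\log\beta$. Screening therefore acts with a delay in the radial variable, and it overshoots once the delay is too long. Negative curvature is essential here, as the tree structure is for the hard-core model in \cite{Kelly}. Our result does not cover the flat plane, nor the gas of \cite{NAKP} without image charges.

The proof combines three ideas with known antecedents. The first is a bound on the density by averaging over circles, as in \cite{Thoma}. The second is a recursion for the density of a repulsive gas, in the spirit of \cite{Weitz,MP}. In those works the recursion is a contraction, whereas ours is not, and we contract only the response to a single test charge. The third is the theory of the delayed logistic equation \cite{Hutch,Wright,Jones}, including the computer-assisted proof of Wright's conjecture \cite{vdBJ}.

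The paper is organised as follows. Section~\ref{model} introduces the gas, relates it to known cases and states the theorem. Section~\ref{finite} gives estimates on the correlation functions that are uniform in the volume. In Section~\ref{global} we derive the delay equation, and then treat the fluid phase in Subsection~\ref{fluid} and the shell phase in Subsection~\ref{shell}. Section~\ref{summary} is a summary. Elementary integral estimates are collected in Appendix~\ref{app}.

\section{A family of Coulomb gases inside a mirror}\label{model}

The model is conformally covariant, so the ellipse or any other Jordan domain is reduced to the unit disc $\D$ by the Riemann map. On $\D$ we put
\begin{equation}
t(z)=-\log(1-|z|^2),\qquad
dm(z)=\frac{d^2z}{\pi(1-|z|^2)^2}=e^{t}\,dt\,\frac{d\theta}{2\pi},
\end{equation}
\begin{equation}
q(z,w)=\frac{|1-z\bar w|^2}{(1-|z|^2)(1-|w|^2)},\qquad
G(z,w)=-\log\Big|\frac{z-w}{1-z\bar w}\Big|=-\frac12\log\Big(1-\frac1q\Big).
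\end{equation}
The measure $m$ and the functions $q$ and $G$ are invariant under the M\"obius maps of $\D$. Up to a bounded error, $t(z)$ is the hyperbolic distance from $z$ to $0$. We will use
\begin{equation}\label{basic}
\int F(q(z,w))\,dm(w)=\int_1^\infty F(q)\,dq,\qquad e^{|t(z)-t(w)|}\le4q(z,w).
\end{equation}

For a bounded activity $\lambda\ge0$ of compact support, the gas is the point process with grand canonical partition function
\begin{equation}
Z(\lambda)=\sum_{N\ge0}\frac1{N!}\int\prod_{j<l}e^{-\beta G(z_j,z_l)}\prod_{j=1}^N\lambda(z_j)\,dm(z_j).
\end{equation}
We confine the particles to the disc $D_T=\{t<T\}$ and fill it with a background of density $\rb$. The mean of $G(z,\cdot)$ over the circle $|w|=r$ is $-\log\max(|z|,r)$, which gives
\begin{equation}\label{background}
\int_{D_T}G(z,w)\,dm(w)=\tfrac12(T-t(z))+c_T,\qquad z\in D_T,\quad 0<c_T<\tfrac12 .
\end{equation}
After absorbing $c_T$ into the fugacity $\zeta$, the activity of the plasma is
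\begin{equation}\label{activity}
\lambda_T(z)=\zeta\,e^{\kappa(T-t(z))}\,\mathbf 1_{D_T}(z),\qquad \kappa=\tfrac12\beta\rb .
\end{equation}
Here $\kappa^{-1/2}$ is the Debye length in the metric of curvature $-1$. The thermodynamic limit is $T\to\infty$ with $\beta,\rb,\zeta$ fixed. Correlation functions are taken with respect to $m$, and $\rho_T$ denotes the one-point function, which is radial.

Let us point out the relation to \cite{NAKP}. With respect to Lebesgue measure, and up to a constant per particle, the Boltzmann weight on $D_T^N$ is
\begin{equation}
\prod_{j<l}|z_j-z_l|^\beta\prod_j(1-|z_j|^2)^a\prod_{j,l}|1-z_j\bar z_l|^{-\beta/2},\qquad a=\kappa-2+\frac\beta2 .
\end{equation}
The first two products are the circular gas of \cite{NAKP} at general $\beta$. The third is the interaction with the images.

At $\beta=2$, Cauchy's determinant shows that the gas is determinantal, with a kernel that is diagonal in the monomials $z^n$. Each eigenvalue tends to $1$ as $T\to\infty$. The kernel with respect to $d^2z$ therefore tends to
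\begin{equation}
\frac{a+1}{\pi}\,\frac{(1-|z|^2)^{a/2}(1-|w|^2)^{a/2}}{(1-z\bar w)^{a+2}},
\end{equation}
which is the interior kernel of \cite{ZS,NAKP}.

The phase diagram is governed by the parameter
\begin{equation}
\alpha=\kappa\log\beta .
\end{equation}

\begin{thm}
Let $0<\varepsilon<1$ and $M\ge1$. There are positive constants $\kappa_0,\gamma,\delta,C$, depending only on $\varepsilon$ and $M$, such that the following holds whenever $\beta\ge2$, $0<\kappa\le\kappa_0$ and $M^{-1}\le\zeta/\rb\le M$.
\begin{itemize}
\item[(i)] \emph{(Fluid.)} If $\alpha\le\pi/2-\varepsilon$, then
\begin{equation}\label{decay}
|\rho_T(z)/\rb-1|\le Ce^{-\gamma\kappa(T-t(z))},\qquad z\in D_T .
\end{equation}
All correlation functions converge locally uniformly as $T\to\infty$. The limiting process is M\"obius invariant and does not depend on $\zeta$.

\item[(ii)] \emph{(Shells.)} If $\alpha\ge\pi/2+\varepsilon$, there is $L<\infty$, independent of $T$, with the following property. Every interval of length $L$ in $[0,T]$ contains two intervals $I^+$ and $I^-$ of length $\delta/\kappa$ such that
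\begin{equation}\label{osc}
\rho_T\ge(1+\delta)\rb\ \text{ for }t\in I^+,\qquad \rho_T\le(1-\delta)\rb\ \text{ for }t\in I^- .
\end{equation}
There is no thermodynamic limit, since
\begin{equation}\label{nolimit}
\liminf_{T\to\infty}\rho_T(0)\le(1-\delta)\rb,\qquad \limsup_{T\to\infty}\rho_T(0)\ge(1+\delta)\rb .
\end{equation}
No limit in law $\Pi$ along a sequence $T\to\infty$ is M\"obius invariant. For each such $\Pi$ there are deterministic concentric annuli $A_i^\pm$, tending to $\partial\D$, such that almost surely, for all large $i$,
\begin{equation}\label{as}
\Pi(A_i^+)\ge(1+\tfrac\delta2)\rb\,m(A_i^+),\qquad \Pi(A_i^-)\le(1-\tfrac\delta2)\rb\,m(A_i^-).
\end{equation}

\item[(iii)] \emph{(Separated shells.)} If $\alpha\ge C$, then in {\rm(ii)} one can take $\rho_T\ge\delta\beta^\kappa\rb$ on $I^+$, and $\rho_T\le\exp(-\delta\beta^\kappa)\rb$ on an interval $I^-$ of length $\delta\beta^\kappa/\kappa$.
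\end{itemize}
\end{thm}

At fixed small density we have $\alpha=\frac12\rb\beta\log\beta$, which gives \eqref{bstar}. At fixed small $\kappa$ the transition takes place at $\log\beta=(\pi/2+o(1))/\kappa$, and the gas is ordered at all lower temperatures. In an ellipse the shells follow the level lines of the Green function.

\section{Density correlation functions at finite volume}\label{finite}

From now on $\beta\ge2$, $\kappa\le1/8$ and $R=\log\beta$, so that $e^\alpha=\beta^\kappa$. The constants $C,c>0$ depend only on $M$. A constant $C_A$ may also depend on $\varepsilon$ and on an upper bound $A$ for $\alpha$. We use the kernels
\begin{equation}
f=1-e^{-\beta G},\qquad g=\min\big(1,(\beta/q)^{7/8}\big),\qquad k=(\beta/q)^{3/4},\qquad k_0=\min(1,k),
\end{equation}
which satisfy $f\le g\le k_0\le k$. In Appendix~\ref{app} we show that
\begin{gather}
\int g(z,w)k(x,w)\,dm(w)\le C\beta^{3/4}k(x,z),\qquad \int g(z,w)k(z,w)\,dm(w)\le C\beta,\label{conv1}\\
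\int g(z,w)k_0(x,w)\,dm(w)\le C\beta\,k_0(x,z).\label{conv2}
\end{gather}

A \emph{test charge} is a pair $\xi=(x,s)\in\D\times[0,1]$. It changes an activity $\lambda$ into $\lambda^\xi=\lambda e^{-s\beta G(x,\cdot)}$. We call $\lambda$ \emph{admissible} if it arises from some $\lambda_T$ with $\zeta\le M\rb$ by a M\"obius map and finitely many test charges.

Let $h(z)=\sum_jG(z,z_j)$ be the potential of the particles, and put
\begin{equation}
r_\lambda(z)=\frac{Z(\lambda^{(z,1)})}{Z(\lambda)}=\Ex_\lambda\, e^{-\beta h(z)},\qquad
u_\lambda(\xi,z)=\log\frac{r_{\lambda^\xi}(z)}{r_\lambda(z)} .
\end{equation}
The density is $\rho_\lambda=\lambda r_\lambda$. The higher correlation functions are
\begin{equation}\label{product}
\rho_\lambda(z_1,\dots,z_n)=\prod_{i=1}^n\rho_{\lambda_i}(z_i),
\end{equation}
where $\lambda_i$ is $\lambda$ with the test charges $(z_1,1),\dots,(z_{i-1},1)$.

\subsection{An upper bound on the density}

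The activity \eqref{activity} is exponentially large far from the wall. Nevertheless the density is bounded, and the bound is not affected by test charges.

\begin{lem}\label{bound}
For every admissible $\lambda$ and every test charge $\xi$,
\[
\lambda\,r_{\lambda^\xi}\le\br:=(1+M)e^{\alpha+2}\rb .
\]
In particular $\rho_\lambda\le\br$, and $\beta\br\le C\kappa\beta^\kappa$.
\end{lem}

\begin{proof}
By invariance we may omit the M\"obius map. Let $\hat\lambda$ be $\lambda$ without the factor $\mathbf 1_{D_T}$. Fix $z$, and let $\langle\cdot\rangle$ denote the average with respect to the probability measure $p(q(z,w))\,dm(w)$, where
\[
p(q)=\kappa\beta^\kappa q^{-1-\kappa}\,\mathbf 1_{q>\beta}\le\rb/2 .
\]
The function $t-\log q(z,\cdot)$ is harmonic. Hence
\[
\langle t\rangle=t(z)+\int p(q)\log q\,dq=t(z)+R+1/\kappa .
\]

Write $G(q)=-\frac12\log(1-1/q)$. The mean of $G(x,\cdot)$ over the circle $q(z,\cdot)=q'$ is $\min(G(x,z),G(q'))$. This has two consequences. First, $\beta\langle G(x,\cdot)\rangle\le\beta G(\beta)\le1$. Second, with $q=q(x,z)$,
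\begin{equation}\label{gain}
\beta\big(G(x,z)-\langle G(x,\cdot)\rangle\big)\ge\frac\beta2\int_q^\infty\Big(\frac1q-\frac1{q'}\Big)p(q')\,dq'
\ge\frac{\beta\,p(q)}{2\kappa(1+\kappa)}\ge\frac{p(q)}{2\rb}.
\end{equation}

Put $S_j=p(q(z,z_j))/(2\rb)\le1/4$ and $S=\sum_jS_j$. We apply \eqref{gain} to the particles, and its weaker form with right-hand side $0$ to the test charges in $\lambda$. We then insert $\xi$ and use Jensen's inequality. This gives
\[
\hat\lambda(z)e^{-\beta h(z)}\le e^{\alpha+1-S}\exp\big\langle\log(\hat\lambda e^{-\beta h})\big\rangle
\le e^{\alpha+2}\,e^{-S}\big\langle\hat\lambda^\xi e^{-\beta h}\big\rangle .
\]
Now take the expectation $\Ex$ for the activity $\lambda^\xi$. Outside $D_T$ we have $\hat\lambda^\xi\le\zeta$, so that part of $\Ex\,e^{-S}\langle\hat\lambda^\xi e^{-\beta h}\rangle$ is at most $M\rb$. Inside $D_T$, the factor $\lambda^\xi(w)e^{-\beta h(w)}$ is the weight for adding a particle at $w$. That part therefore equals
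\[
\Ex\sum_j2\rb S_j\,e^{-(S-S_j)}\le2e^{1/4}\rb\,\Ex\,[Se^{-S}]\le2e^{-3/4}\rb\le\rb .\qedhere
\]
\end{proof}

\subsection{Response to a test charge}

Define $\cE_\lambda$ by
\begin{equation}\label{meanfield}
\log r_\lambda(z)=-\int f(z,w)\rho_\lambda(w)\,dm(w)+\cE_\lambda(z).
\end{equation}
The integral grows linearly with the distance from the wall. The next lemma shows that the remainder is small uniformly in the volume.

\begin{lem}\label{response}
If $\kappa\le c$, then for every admissible $\lambda$ and every $\xi=(x,s')$,
\[
|u_\lambda(\xi,z)|\le C\kappa e^\alpha k_0(x,z),\qquad |\cE_\lambda(z)|\le C\kappa^2 .
\]
\end{lem}

\begin{proof}
Let $\eta=(z,s)$. On $[0,1]\times\D$ put
\[
dF_z=\beta G(z,w)e^{-s\beta G(z,w)}\,ds\,dm(w).
\]
The $w$-marginal of $F_z$ is $f(z,w)\,dm(w)$. Differentiating $\log Z(\lambda^\eta)$ in $s$ and integrating over $[0,1]$, we get
\begin{equation}\label{rec}
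\log r_\lambda(z)=-\int\lambda(w)r_{\lambda^\eta}(w)\,dF_z=-\int\rho_\lambda(w)e^{u_\lambda(\eta,w)}\,dF_z .
\end{equation}
Subtracting \eqref{rec} from the same identity for $\lambda^\xi$ gives
\begin{equation}\label{recu}
u_\lambda(\xi,z)=\int\rho_\lambda(w)e^{u_\lambda(\eta,w)}\Big[1-e^{-s'\beta G(x,w)}e^{u_{\lambda^\eta}(\xi,w)}\Big]dF_z .
\end{equation}
The integrand is $P_1-P_3$, where
\[
P_1=\lambda r_{\lambda^\eta},\qquad P_2=P_1e^{-s'\beta G(x,\cdot)},\qquad P_3=P_2e^{u_{\lambda^\eta}(\xi,\cdot)}=\lambda^\xi r_{\lambda^{\xi\eta}} .
\]
By Lemma~\ref{bound}, all three lie in $[0,\br]$. Hence
\begin{equation}\label{iter}
|u_\lambda(\xi,z)|\le\br\int f(z,w)\Big[f(x,w)+\min\big(1,\sup_s|u_{\lambda^\eta}(\xi,w)|\big)\Big]dm(w).
\end{equation}

Fix a compact set that contains the support of $\lambda$. Let $U$ be the supremum of $|u|/k(x,z)$ over all $x,z$ in this set, and over all activities obtained from $\lambda$ by test charges in this set. It is finite by \eqref{rec} and Lemma~\ref{bound}. By \eqref{iter} and \eqref{conv1},
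\[
U\le C\br\beta^{3/4}(1+U),\qquad\text{where}\quad\br\beta^{3/4}\le C\kappa\beta^{\kappa-1/4}.
\]
For small $\kappa$ it follows that $U\le C\kappa\beta^{\kappa-1/4}\le1$, whatever the compact set. The bracket in \eqref{iter} is thus at most $2k_0(x,w)$, and \eqref{conv2} gives the first claim.

By \eqref{rec},
\begin{equation}\label{Eformula}
\cE_\lambda(z)=-\int\rho_\lambda(w)\big(e^{u_\lambda(\eta,w)}-1\big)\,dF_z .
\end{equation}
Both $\rho_\lambda$ and $\rho_\lambda e^{u_\lambda}$ are at most $\br$. So by \eqref{conv1},
\[
|\cE_\lambda|\le\br\,U\cdot C\beta\le C\kappa^2\beta^{2\kappa-1/4}\le C\kappa^2 .\qedhere
\]
\end{proof}

\subsection{Comparison of two gases}

For bounded $\alpha$, the density controls all other correlation functions. We call a function $\omega>0$ \emph{slowly varying} if $\omega(w)\le2q(z,w)^\kappa\omega(z)$ for all $z,w$. By \eqref{basic}, the functions $e^{\gamma\kappa t}$ with $0\le\gamma\le1$ are slowly varying. So are their M\"obius images, and positive linear combinations of these.

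\begin{lem}\label{compare}
Let $\alpha\le A$ and $\kappa\le1/C_A$. Suppose that $\lambda,\lambda'$ are admissible and that $|\rho_\lambda-\rho_{\lambda'}|\le\br\,\omega$ on $\D$, with $\omega$ slowly varying. Then
\[
|\cE_\lambda-\cE_{\lambda'}|\le C_A\kappa^2\omega,\qquad
|\rho_\lambda(z_1,\dots,z_n)-\rho_{\lambda'}(z_1,\dots,z_n)|\le\br^{\,n}\sum_{i=1}^n4^{i-1}\omega(z_i).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{response} we may assume $e^{|u|}\le2$ throughout. Since $fq^\kappa\le e^\alpha g$, the estimate \eqref{conv2} gives
\begin{equation}\label{conv3}
\br\int f(z,w)k_0(x,w)\omega(w)\,dm(w)\le C_A\kappa\,k_0(x,z)\omega(z).
\end{equation}
Let $(\mu,\mu')$ run over the pairs obtained by adding the same $n$ test charges to $\lambda$ and to $\lambda'$. Put
\[
a_n=\sup\frac{|\rho_\mu(z)-\rho_{\mu'}(z)|}{\br\,\omega(z)},\qquad
b_n=\sup\frac{|u_\mu(\xi,z)-u_{\mu'}(\xi,z)|}{k_0(x,z)\,\omega(z)} .
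\]
As before, all points are restricted to an arbitrarily large compact set. Then $a_n$ and $b_n$ are bounded in $n$, and $a_0\le1$.

From $\rho_{\mu^\xi}=\rho_\mu e^{-s'\beta G(x,\cdot)+u_\mu(\xi,\cdot)}$ we get
\[
a_{n+1}\le2(a_n+b_n).
\]
The bracket in \eqref{recu} is at most $C_Ak_0(x,w)$ in modulus. We subtract the identities \eqref{recu} for $\mu$ and $\mu'$, change one factor at a time, and use \eqref{conv3}. This yields
\[
b_n\le C_A\kappa\,(a_n+b_n+b_{n+1}).
\]
Put $a_*=\sup4^{-n}a_n$ and $b_*=\sup4^{-n}b_n$. The two inequalities give
\[
a_*\le\max\big(1,\tfrac12(a_*+b_*)\big),\qquad b_*\le C_A\kappa\,(a_*+5b_*).
\]
For small $\kappa$ this implies $a_*\le1$ and $b_*\le C_A\kappa$.

The second claim now follows from \eqref{product}. The integrands of \eqref{Eformula} for $\lambda$ and $\lambda'$ differ by at most $C_A\kappa\br\,k_0(z,w)\omega(w)$. So the first claim follows from \eqref{conv3} with $x=z$.
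\end{proof}

\section{Global density at weak screening}\label{global}

We return to $\lambda=\lambda_T$, and measure the distance from the wall by $\sigma=\kappa(T-t)$. Put $X(\sigma)=\rho_T/\rb$ for $0\le\sigma\le\kappa T$, and $X(\sigma)=0$ for $\sigma<0$. Define
\begin{equation}\label{Ydef}
Y(\sigma)=\log\frac\zeta\rb+\sigma-\int_{-\infty}^{\sigma-\alpha}X(\sigma')\,d\sigma',\qquad\text{so that}\qquad Y'(\sigma)=1-X(\sigma-\alpha).
\end{equation}

\begin{lem}\label{delay}
For $\kappa\le c$ and $0\le\sigma\le\kappa T$ we have $X=e^{Y+\Theta}$, where
\begin{equation}\label{Theta}
X\le Ce^\alpha,\qquad|\Theta(\sigma)|\le C\kappa\Big(1+\sup_{[\sigma-2\alpha,\,\sigma-\alpha]}X\Big).
\end{equation}
\end{lem}

\begin{proof}
The bound on $X$ is Lemma~\ref{bound}. For $t(z)=t$, let $K(t,t')$ be $e^{t'}$ times the mean of $f(z,\cdot)$ over the circle $t(w)=t'$. In Appendix~\ref{app} we show that
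\begin{equation}\label{step}
\big|K(t,t')-\tfrac\beta2\mathbf 1_{t'>t+R}\big|\le C\beta\,e^{-|t'-t-R|/4}.
\end{equation}
With $\sigma'=\kappa(T-t')$, equation \eqref{meanfield} reads
\begin{equation}\label{radial}
\log X(\sigma)=\log\frac\zeta\rb+\sigma-\rb\int_0^TK(t,t')X(\sigma')\,dt'+\cE_\lambda(z).
\end{equation}
The step function in \eqref{step} produces the integral in \eqref{Ydef}. Therefore
\[
|\Theta(\sigma)|\le C\kappa^2+C\kappa\int_0^Te^{-|t'-t-R|/4}X(\sigma')\,dt' .
\]
We split this integral into three parts.

The part $t'>t+2R$ is at most $C\beta^{-1/4}e^\alpha\le C$. The part $t+R<t'\le t+2R$ is at most $C$ times the supremum in \eqref{Theta}.

For the last part, note that $r_\lambda$ is radial, at most $1$, and subharmonic, being an average of the functions $e^{-\beta h}$. Hence $X(\sigma)e^{-\sigma}$ is non-increasing and at most $M$ for $\sigma\ge0$. For $t'\le t+R$ this gives
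\[
X(\sigma')\le\big(M+X(\sigma-\alpha)\big)e^{\kappa(t+R-t')},
\]
which suffices because $\kappa\le1/8$.
\end{proof}

If $\alpha\le A$, then $|\Theta|\le C_A\kappa$, and we take $\kappa$ so small that $|\Theta|\le1$. In this case $Y\le C_A$ and $|Y'|\le C_A$. Also $Y\ge-C_A$, because $Y'(\sigma)\ge0$ whenever $Y(\sigma-\alpha)\le-1$. Thus for $\sigma>\alpha$, uniformly in $T$, the function $Y$ is a bounded solution of
\begin{equation}\label{wright}
Y'(\sigma)=1-e^{Y(\sigma-\alpha)}
\end{equation}
up to an error $O(\kappa)$. For $X=e^Y$, \eqref{wright} is the delayed logistic equation $X'(\sigma)=X(\sigma)(1-X(\sigma-\alpha))$.

\subsection{The fluid phase}\label{fluid}

Let $\alpha\le\pi/2-\varepsilon$, and take $A=\pi/2$. We use two known facts about \eqref{wright}.

First, for $0\le\alpha<\pi/2$ all roots of $\nu+e^{-\alpha\nu}=0$ have negative real part, so the zero solution is asymptotically stable \cite{HVL}. Second, for $\alpha\le\pi/2$ every solution tends to $0$. This was proved by Wright \cite{Wright} for $\alpha\le3/2$, and by van den Berg and Jaquette \cite{vdBJ} in full. Together these facts show that compact sets of initial data are attracted to $0$ uniformly. Hence $0$ is the only bounded solution on $(-\infty,0]$.

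\medskip\noindent(1) \underline{Approach to homogeneity.}
Put $v=X-1$. We claim that for each $\delta_1>0$ there is $\sigma_*$ such that, for all sufficiently small $\kappa$ and all $T$,
\begin{equation}\label{near}
|v(\sigma)|\le\delta_1\qquad\text{for }\sigma_*\le\sigma\le\kappa T .
\end{equation}
Otherwise there are gases with $\kappa_n\to0$ and points $\sigma_n\to\infty$ at which \eqref{near} fails. Along a subsequence, the delays $\alpha_n$ converge and the functions $Y_n(\sigma_n+\cdot)$ converge locally uniformly on $(-\infty,0]$. The limit is a bounded non-zero solution of \eqref{wright}, which is impossible.

\medskip\noindent(2) \underline{Exponential decay.}
Let $\Phi$ solve $\Phi'(\sigma)=-\Phi(\sigma-\alpha)$, with $\Phi(0)=1$ and $\Phi=0$ on $(-\infty,0)$. The Laplace transform of $\Phi-e^{-\sigma}$ is $(\nu+e^{-\alpha\nu})^{-1}-(\nu+1)^{-1}$. By compactness in $\alpha$, there is $\gamma\in(0,1/4)$, depending only on $\varepsilon$, such that this transform is holomorphic and uniformly $O((1+|\nu|)^{-2})$ for $\mathrm{Re}\,\nu\ge-2\gamma$. Thus $|\Phi(\sigma)|\le C_Ae^{-2\gamma\sigma}$.

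Put
\[
\mathcal N=\max\Big(1,\sup_{0\le\sigma\le\kappa T}e^{\gamma\sigma}|v(\sigma)|\Big)<\infty .
\]
Then $|\rho_T/\rb-1|\le\mathcal Ne^{-\gamma\sigma}$ on all of $\D$, including the region $\sigma<0$. We insert $X=1+v$ into \eqref{radial} and estimate the terms one by one.

By \eqref{background} and the invariance of $\int(\beta G-f)\,dm$,
\[
\rb\int_{D_T}f(z,w)\,dm(w)=\sigma+\mathrm{const}+\rb\int_{\D\setminus D_T}(\beta G-f)(z,w)\,dm(w).
\]
The last term is at most $C_Ae^{-\sigma}$. Indeed, if $T-t\ge R+\log8$, then by \eqref{basic} we have $q\ge e^{T-t}/4\ge2\beta$ and $0\le\beta G-f\le(\beta/q)^2$. So the term is at most $C\kappa e^{-(\sigma-\alpha)/\kappa}$. In the remaining case $\sigma\le\alpha+1$, and the term is at most $C\rb\beta(1+R)\le C_A$.

By \eqref{step},
\[
\Big|\rb\int_0^TK(t,t')v(\sigma')\,dt'-\int_0^{(\sigma-\alpha)_+}v\Big|\le C_A\kappa\,\mathcal Ne^{-\gamma\sigma}.
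\]

To estimate $\cE_\lambda$, choose a M\"obius map $\phi$ with $\phi(z)=0$. Apply Lemma~\ref{compare} to $\lambda'=\lambda\circ\phi$ and $\omega=\mathcal N(e^{-\gamma\sigma}+e^{-\gamma\sigma\circ\phi})$. Since $\cE_{\lambda'}(z)=\cE_\lambda(0)$ and $\sigma(0)\ge\sigma(z)$, we obtain
\[
|\cE_\lambda(z)-\cE_\lambda(0)|\le C_A\kappa^2\mathcal Ne^{-\gamma\sigma(z)}.
\]

Finally, let $\delta_1\le1/2$. By \eqref{near}, $|\log(1+v)-v|\le\delta_1|v|$ for $\sigma\ge\sigma_*$. This difference is bounded by $C_A$ for $\sigma\le\sigma_*$.

Altogether there is a constant $c_0$ such that
\begin{equation}\label{volterra}
v(\sigma)+\int_0^{(\sigma-\alpha)_+}v=c_0+\mathcal R(\sigma),\qquad
|\mathcal R(\sigma)|\le Be^{-\gamma\sigma},
\end{equation}
where $B=C_A\big(e^{\gamma\sigma_*}+(\delta_1+\kappa)\mathcal N\big)$. Setting $\sigma=0$ shows that $|c_0|\le C_A+B$. The Volterra equation \eqref{volterra} has the solution
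\[
v(\sigma)=c_0\Phi(\sigma)+\mathcal R(\sigma)-\int_0^{(\sigma-\alpha)_+}\Phi(\sigma-\alpha-s)\mathcal R(s)\,ds .
\]
Hence $\mathcal N\le C_A\big(e^{\gamma\sigma_*}+(\delta_1+\kappa)\mathcal N\big)$. We choose first $\delta_1$ and then $\kappa_0$ small, and obtain a bound on $\mathcal N$ that depends only on $\varepsilon$ and $M$. This proves \eqref{decay}.

\medskip\noindent(3) \underline{The thermodynamic limit.}
Let $\phi$ be any M\"obius map of $\D$. Compare $\lambda_T$ with $\lambda_{T'}\circ\phi$, where the two fugacities may differ. By \eqref{decay}, Lemma~\ref{compare} applies with
\[
\omega=C_A\big(e^{-\gamma\kappa(T-t)}+e^{-\gamma\kappa(T'-t\circ\phi)}\big),
\]
and this tends to $0$ locally uniformly as $T,T'\to\infty$. So the correlation functions converge, and their limits depend neither on $\zeta$ nor on $\phi$. The $n$-point functions are bounded by $\br^{\,n}$, so the point processes converge too. Part (i) is proved.

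\subsection{The shell phase}\label{shell}

We construct a sequence of times $\sigma_1<\sigma_2<\cdots$, with bounded gaps, at which the oscillation is renewed. All statements below hold as long as $\sigma\le\kappa T$.

\medskip\noindent(1) \underline{Large delay, $\alpha\ge A$.}
Here $A$ is a large constant depending only on $M$. Take $\kappa$ so small that, by \eqref{Theta}, $|\Theta(\sigma)|\le1$ whenever $X\le1$ on $[\sigma-2\alpha,\sigma-\alpha]$. Call $\sigma_j$ a \emph{starting time} if
\[
|Y(\sigma_j)|\le3+\log M,\qquad X\le1\ \text{ on }[\sigma_j-2\alpha,\sigma_j),\qquad\int_{\sigma_j-\alpha}^{\sigma_j}X\le1 .
\]
For example, $\sigma_1=0$ is a starting time.

On $[\sigma_j,\sigma_j+\alpha)$ we have $|\Theta|\le1$ and $Y=\sigma-\sigma_j+O(1)$. Hence there is $c_1=c_1(M)>0$ with
\begin{equation}\label{peak}
X\ge c_1e^\alpha\qquad\text{on }[\sigma_j+\alpha-1,\ \sigma_j+\alpha].
\end{equation}
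By \eqref{Ydef} it follows that $Y(\sigma)\le C+\sigma-\sigma_j-c_1e^\alpha$ for $\sigma\ge\sigma_j+2\alpha$. Moreover $|\Theta|\le C\kappa e^\alpha\le\frac14c_1e^\alpha$ for small $\kappa$. If $A$ is large, we conclude that
\begin{equation}\label{gap}
Y\le-\tfrac34c_1e^\alpha<-3,\qquad X\le\exp(-\tfrac12c_1e^\alpha)\le e^{-2}
\qquad\text{on }[\sigma_j+2\alpha,\ \sigma_j+\tfrac18c_1e^\alpha],
\end{equation}
and also that $\frac18c_1e^\alpha\ge5\alpha$.

Let $\sigma_{j+1}$ be the first time after $\sigma_j+4\alpha$ at which $Y=-3$. By \eqref{gap} and induction in steps of length $\alpha$, we have
\[
|\Theta|\le1,\qquad X\le e^{Y+1}\le e^{-2},\qquad Y'\ge\tfrac12\qquad\text{on }[\sigma_j+4\alpha,\sigma_{j+1}].
\]
Since $Y(\sigma_j+4\alpha)\ge-C\alpha e^\alpha$, it follows that $5\alpha\le\sigma_{j+1}-\sigma_j\le C\alpha e^\alpha$. Furthermore
\[
\int_{\sigma_{j+1}-\alpha}^{\sigma_{j+1}}X\le\int_0^\infty e^{-2-s/2}\,ds\le1 .
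\]
So $\sigma_{j+1}$ is again a starting time. Now \eqref{peak} and \eqref{gap} prove part (iii), and \eqref{osc} for $\alpha\ge A$.

\medskip\noindent(2) \underline{Moderate delay, $\pi/2+\varepsilon\le\alpha\le A$.}
We adapt the classical return map for slowly oscillating solutions \cite{Wright,Jones}, so that it tolerates an error acting for arbitrarily long times. All estimates are uniform, since $\alpha$ and $\zeta/\rb$ lie in compact intervals.

The function $y(s)=Y(\alpha s)$ equals $\log(\zeta/\rb)+\alpha s$ on $[0,1]$. For $s>1$ it solves
\begin{equation}\label{unit}
y'(s)=\alpha\big(1-e^{y(s-1)}\big)
\end{equation}
up to an error $O(\kappa)$. Solutions of \eqref{unit} without error will be called \emph{exact}. Let $\mathcal K$ be the compact set of functions $\varphi$ on $[-1,0]$ that obey the a priori bounds on $|y|$ and $|y'|$, vanish at $0$, and do not change sign.

Consider the exact solution with data $\varphi\in\mathcal K\setminus\{0\}$. On $[0,1]$ it is monotone, its sign is opposite to that of $\varphi$, and $|y(1)|\asymp\|\varphi\|_{L^1}$. After that, $|y|$ is non-increasing until $y$ vanishes.

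Because $\alpha>1$, we have $\alpha|1-e^y|\ge|y|$ for small $y$. So if $y$ is small and of one sign on $[s-1,s+1]$, and $|y|$ is non-increasing there, then
\[
|y(s)|-|y(s+1)|=\alpha\int_{s-1}^s|1-e^y|\ge|y(s)| .
\]
This rules out a monotone approach to $0$. Therefore $y$ has a first zero $s_1>1$, and $s_1\le3$ if $\varphi$ is small.

Also $y(s_1-1)\ne0$. Otherwise $y$ would vanish on $[0,s_1-1]$ and be constant on $[1,s_1]$. Thus $y$ has a strict sign on $[s_1-1,s_1)$, and $y'(s_1)\ne0$. We call such a zero \emph{regular}. Regular zeros persist under perturbations that are small in $C^1$. In particular, $s_1$ and the return map $\mathcal P\varphi=y(s_1+\cdot)|_{[-1,0]}$ are continuous on $\mathcal K\setminus\{0\}$.

Next we show that small data grow. As $\alpha>\pi/2$, the equation $\nu e^\nu=-\alpha$ has a root $\nu=\nu_1+i\nu_2$ with $\nu_1>0$ and $\pi/2<\nu_2<\pi$. Indeed, on the curve $\nu_1=-\nu_2\cot\nu_2$, the quantity $-\nu e^\nu=\nu_2e^{\nu_1}/\sin\nu_2$ increases from $\pi/2$ to $\infty$. For an exact solution put
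\[
W(s)=y(s)+\nu\int_{-1}^0e^{-\nu\tau}y(s+\tau)\,d\tau .
\]
Differentiation gives
\begin{equation}\label{W}
W'=\nu W+y'(s)+\alpha y(s-1)=\nu W+O\big(y(s-1)^2\big).
\end{equation}
Define the amplitude of $\varphi$ by $b(\varphi)=|W(0)|$. The numbers $e^{-\nu\tau}$ lie in a sector of opening $\nu_2<\pi$, and $\varphi$ has one sign. Hence $b(\varphi)\asymp\|\varphi\|_{L^1}$ on $\mathcal K$.

For small $\varphi$ we have $|y|\le C_A\|\varphi\|_{L^1}$ on $[0,s_1]$. So the error in \eqref{W} integrates to $O(\|\varphi\|_\infty\|\varphi\|_{L^1})$, which is $o(b(\varphi))$ as $\varphi\to0$ in $\mathcal K$. Since $s_1>1$, there is $b_0>0$ such that
\[
b(\mathcal P\varphi)\ge e^{\nu_1/2}\,b(\varphi)\qquad\text{for }0<b(\varphi)\le b_0 .
\]
On $\{b\ge b_0\}$, the amplitude $b(\mathcal P\varphi)$ is bounded below by compactness. Consequently, for every sufficiently small $b_1>0$, the compact set $\mathcal K_1=\{\varphi\in\mathcal K:b(\varphi)\ge b_1\}$ has the property
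\begin{equation}\label{trap}
\inf_{\varphi\in\mathcal K_1}b(\mathcal P\varphi)>b_1 .
\end{equation}

We now follow the actual function $y$. The exact solution with the same values on $[0,1]$ has a regular zero at a bounded time. To see this, let $s_0$ be the first time at which it is non-negative. This time is finite, by the inequality that excluded a monotone approach to $0$. The solution increases on $[s_0,s_0+1]$, and the argument above shows that its next zero is regular.

On bounded intervals, $y$ differs by $O(\kappa)$ in $C^1$ from the exact solution with the same data. If $b_1$ and then $\kappa$ are chosen small, $y$ therefore has a regular zero whose preceding unit segment lies in $\mathcal K_1$. By \eqref{trap} and the compactness of $\mathcal K_1$, the next zero of $y$ is again of this kind. It follows after a time between $1$ and $C_A$. We iterate, and denote the corresponding zeros of $Y$ by $\sigma_j$.

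The values $Y(\sigma_j+\alpha)$ alternate in sign, and their moduli are at least $b_1/C_A$. Since $|Y'|\le C_A$ and $|\Theta|\le C_A\kappa$, this proves \eqref{osc} in the remaining range.

\medskip\noindent(3) \underline{Absence of a limit.}
In both cases we have found an offset $d\in\{\alpha,2\alpha\}$ such that $X(\sigma_j+d)\ge1+\delta$ for infinitely many $j$. There is another such offset for which $X(\sigma_j+d)\le1-\delta$ for infinitely many $j$.

The function $X$ depends continuously on $(\sigma,T)$. At each $\sigma_j>0$, $Y$ crosses a fixed level with a slope bounded away from zero. So $\sigma_j$ is continuous in $T$ as long as $\sigma_j<\kappa T$.

For fixed $j$, the inequality $\sigma_j+d<\kappa T$ holds for all large $T$ and fails for small $T$. Decreasing $T$ until it first fails, we find $T_j$ with $\sigma_j+d=\kappa T_j$. Then $T_j\to\infty$ and $\rho_{T_j}(0)=\rb X(\sigma_j+d)$. This proves \eqref{nolimit}.

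\medskip\noindent(4) \underline{Shells in almost every sample.}
Let $\Pi$ be a limit in law along $T_n\to\infty$. Such limits exist by Lemma~\ref{bound}. By \eqref{product}, the same lemma shows that all moments of the particle numbers in compact sets converge.

Pass to a further subsequence along which, for every $i$, the intervals $I^\pm\subset[iL,(i+1)L]$ of \eqref{osc} converge. Let $A_i^\pm$ be the annuli given by the limiting intervals. Then
\[
\Ex\,\Pi(A_i^+)\ge(1+\delta)\rb\,m(A_i^+),\qquad \Ex\,\Pi(A_i^-)\le(1-\delta)\rb\,m(A_i^-).
\]
The intensity of a M\"obius invariant process is a multiple of $m$, so $\Pi$ is not invariant.

In the rest of this proof, $C'$ may depend on $\beta$ and $\kappa$. By \eqref{product} and Lemma~\ref{response},
\[
\rho_\lambda(x,z)-\rho_\lambda(x)\rho_\lambda(z)\le C'k(x,z).
\]
Together with \eqref{mean} below, this gives $\mathrm{Var}\,\Pi(A_i^\pm)\le C'm(A_i^\pm)$. Since $m(A_i^\pm)$ grows exponentially in $i$, Chebyshev's inequality and the Borel--Cantelli lemma yield \eqref{as}. This completes the proof of the theorem.\qed

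\section{Summary}\label{summary}

The Coulomb gas inside a mirror has two phases when its Debye length is large. Starting from $\beta=2$, it keeps a homogeneous and conformally invariant limit until $\kappa\log\beta$ approaches $\pi/2$. Beyond this value the wall determines the positions of infinitely many shells, and conformal invariance is broken in every limit state. The threshold is the Hopf bifurcation of the delayed logistic equation. This equation governs the density up to an error that does not accumulate with the volume.

Three questions remain open. The first is whether the gas of \cite{NAKP} without image charges has the same transition. Its dense boundary layer should act as a mirror, but we have no proof of this. The second is the behaviour for large $\kappa$, where the curvature is negligible on the Debye scale and a lattice is expected instead of shells. The third is the nature of the transition inside the window around $\alpha=\pi/2$.

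\appendix
\section{Integrals over circles}\label{app}

Let $t=t(z)$, and write $\mathcal M_{t'}$ for the mean over the circle $t(w)=t'$. We have $q^{-1}=e^{-t-t'}|1-z\bar w|^{-2}$. The classical bound $\mathcal M_{t'}|1-z\bar w|^{-3/2}\le C(1-|zw|^2)^{-1/2}$ gives
\begin{equation}\label{mean}
\mathcal M_{t'}\,q^{-3/4}\le C\min\big(e^{-3t/4-t'/4},\,e^{-t/4-3t'/4}\big).
\end{equation}
The identity $\mathcal M_{t'}|1-z\bar w|^{-2}=(1-|zw|^2)^{-1}$ gives
\begin{equation}\label{mean1}
e^{t'}\mathcal M_{t'}\,q^{-1}=\big(1+e^{t-t'}-e^{-t'}\big)^{-1}.
\end{equation}

To prove the first inequality in \eqref{conv1}, we may take $z=0$. By \eqref{mean}, the mean of $k(x,\cdot)$ over the circle $q(0,\cdot)=q'$ is at most $Ck(x,0)q'^{-1/4}$. Moreover
\[
\int_1^\infty\min\big(1,(\beta/q')^{7/8}\big)\,q'^{-1/4}\,dq'\le C\beta^{3/4},
\]
and the inequality follows. The second inequality in \eqref{conv1} is immediate from \eqref{basic}.

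The left-hand side of \eqref{conv2} is at most $C\beta k(x,z)$ by \eqref{conv1}. By the Cauchy--Schwarz inequality it is also at most $\|g\|_{L^2(m)}\|k_0\|_{L^2(m)}\le C\beta$. This proves \eqref{conv2}.

It remains to prove \eqref{step}. For $t'\le t+R$, the inequality $f\le k$ and \eqref{mean} give
\[
K(t,t')\le C\beta^{3/4}e^{(t'-t)/4}=C\beta\,e^{(t'-t-R)/4}.
\]
For $t'>t+R$ we have $\beta/q\le4e^{t+R-t'}$ by \eqref{basic}, and $f=\frac\beta{2q}\big(1+O(\beta/q)\big)$. With \eqref{mean1} this gives $K(t,t')=\frac\beta2\big(1+O(e^{t+R-t'})\big)$.

\begin{thebibliography}{99}

\bibitem{NAKP} T. Nagao, G. Akemann, M. Kieburg and I. Parra, Families of two-dimensional Coulomb gases on an ellipse: correlation functions and universality, J. Phys. A 53 (2020) 075201, arXiv:1905.07977.

\bibitem{ZS} K. \.Zyczkowski and H.-J. Sommers, Truncations of random unitary matrices, J. Phys. A 33 (2000) 2045.

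\bibitem{AB} Y. Ameur and S.-S. Byun, Almost-Hermitian random matrices and bandlimited point processes, arXiv:2101.03832.

\bibitem{Am} Y. Ameur, Bulk universality of scaling limits for the almost Hermitian Coulomb gas, arXiv:2610.25364.

\bibitem{CW} J. Cronvall and A. Wennman, A direct approach to soft and hard edge universality for random normal matrices, arXiv:2511.18628.

\bibitem{BGNW} R. Butez, D. Garc\'ia-Zelada, A. Nishry and A. Wennman, Universality of outliers in weakly confined Coulomb-type systems, arXiv:2104.03959.

\bibitem{CLWH} J. M. Caillol, D. Levesque, J. J. Weis and J. P. Hansen, A Monte Carlo study of the classical two-dimensional one-component plasma, J. Stat. Phys. 28 (1982) 325.

\bibitem{Lewin} M. Lewin, Coulomb and Riesz gases: the known and the unknown, J. Math. Phys. 63 (2022) 061101.

\bibitem{BL} J. Boursier and T. Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.

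\bibitem{Kunz} H. Kunz, The one-dimensional classical electron gas, Ann. Phys. 85 (1974) 303.

\bibitem{AJJ} M. Aizenman, S. Jansen and P. Jung, Symmetry breaking in quasi-1D Coulomb systems, Ann. Henri Poincar\'e 11 (2010) 1453.

\bibitem{JT} B. Jancovici and G. T\'ellez, Two-dimensional Coulomb systems on a surface of constant negative curvature, J. Stat. Phys. 91 (1998) 953.

\bibitem{FJT} R. Fantoni, B. Jancovici and G. T\'ellez, Pressures for a one-component plasma on a pseudosphere, J. Stat. Phys. 112 (2003) 27.

\bibitem{Kelly} F. P. Kelly, Stochastic models of computer communication systems, J. Roy. Statist. Soc. B 47 (1985) 379.

\bibitem{Thoma} E. Thoma, Overcrowding and separation estimates for the Coulomb gas, Comm. Pure Appl. Math. 77 (2024).

\bibitem{Weitz} D. Weitz, Counting independent sets up to the tree threshold, Proc. 38th ACM Symposium on Theory of Computing (2006) 140.

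\bibitem{MP} M. Michelen and W. Perkins, Analyticity for classical gasses via recursion, Comm. Math. Phys. 399 (2023) 367.

\bibitem{Hutch} G. E. Hutchinson, Circular causal systems in ecology, Ann. New York Acad. Sci. 50 (1948) 221.

\bibitem{Wright} E. M. Wright, A non-linear difference-differential equation, J. Reine Angew. Math. 194 (1955) 66.

\bibitem{Jones} G. S. Jones, The existence of periodic solutions of $f'(x)=-\alpha f(x-1)\{1+f(x)\}$, J. Math. Anal. Appl. 5 (1962) 435.

\bibitem{vdBJ} J. B. van den Berg and J. Jaquette, A proof of Wright's conjecture, J. Differential Equations 264 (2018) 7412.

\bibitem{HVL} J. K. Hale and S. M. Verduyn Lunel, Introduction to Functional Differential Equations, Springer, 1993.

\end{thebibliography}

\end{document}
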